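\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{exa}[Th]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Grb}{\overline{\mathrm{Gr}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Singularities of Schubert varieties in affine Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M15, 14B05, 17B22, 22E67}

\begin{abstract}
We classify, up to smooth equivalence, all the singularities of the spherical Schubert varieties in the affine Grassmannians of complex semisimple groups. To a pair of dominant coweights $\mu\leq\lambda$ we attach a labelled Dynkin diagram, its core, and we prove that it is a complete invariant of the singularity. This holds in every type and in every codimension.
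\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex semisimple group of adjoint type, with simple roots $\alpha_i$, $i\in I$. Its affine Grassmannian $\Gr=G((t))/G[[t]]$ is the union of the orbits $\Gr^\lambda=G[[t]]t^\lambda$, where $\lambda$ runs over the dominant coweights. The closure $\Grb^\lambda$ of such an orbit is called a spherical Schubert variety. It is the union of the $\Gr^\mu$ with $\mu\leq\lambda$. Two pointed varieties $(Y,y)$ and $(Y',y')$ are \emph{smoothly equivalent} if there are a pointed variety $(Z,z)$ and pointed morphisms from it to $(Y,y)$ and to $(Y',y')$, both smooth at $z$. We are concerned with the following problem: given pairs $\mu\leq\lambda$ and $\mu'\leq\lambda'$ for two groups $G$ and $G'$, when are $(\Grb^\lambda,t^\mu)$ and $(\Grb^{\lambda'},t^{\mu'})$ smoothly equivalent?

These singularities control the weight multiplicities and the decomposition numbers of the Langlands dual group, so that each equivalence yields identities between such numbers (see \cite{Ju}). Their transversal slices form one of the main families of conical symplectic singularities \cite{KWWY}.

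When $\lambda$ covers $\mu$, the answer is known. Malkin, Ostrik and Vybornov \cite{MOV} showed that one obtains a Kleinian singularity of type $A$, the closure of a minimal nilpotent orbit, or one of the singularities which they named $ac_n$, $ag_2$ and $cg_2$. Rational intersection cohomology does not separate all of these. They conjectured that the singularities in question are nevertheless inequivalent, and Juteau \cite{Ju} proved this by means of modular representation theory.

For a general pair, sufficient conditions are available. The Levi lemma of \cite{MOV} allows one to delete the nodes of the Dynkin diagram which lie outside the support of $\lambda-\mu$. In type $A$, the singularities are those of nilpotent orbit closures \cite{Lu}, and one has the row and column removal of Kraft and Procesi \cite{KP}, a product decomposition \cite{Ya} and a complementation rule (see \cite{He}). To our knowledge, the literature does not settle whether other equivalences exist. Isomorphism problems of this kind have been studied for hypertoric varieties \cite{Nag} and for quiver varieties of dimension four \cite{LS}.

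Here we solve the problem for all groups and all pairs. We call \emph{core} of $(\lambda,\mu)$ the Dynkin diagram induced on the support of $\lambda-\mu$, with the labels $\langle\lambda,\alpha_i\rangle$ and $\langle\mu,\alpha_i\rangle$ at the node $i$. Our result (Theorem \ref{main}) is that \emph{two singularities are smoothly equivalent if and only if their cores are isomorphic}. So the Levi lemma and the isomorphisms of Dynkin diagrams account for all the equivalences, without exception.

The proof has three steps. First, any equivalence can be replaced by an isomorphism of slices which respects the torus actions. This step combines two known techniques: Moser's method \cite{Mo}, used for symplectic singularities by Namikawa \cite{Nam}, and conjugacy arguments in automorphism groups of singularities, as in \cite{HM}. Maximal tori play a similar role for hypertoric varieties in \cite{Nag,XZ}. Second, the weights of the tangent space give the Dynkin diagram and $\mu$. Third, $\lambda$ is obtained by induction on the dimension, by moving the base point along an invariant curve. Only a subtorus of codimension one fixes the new point, but this turns out to be enough.

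Section 2 introduces the cores and the slices and describes their tangent weights. The three steps are carried out in Section 3. The classification, some consequences and the examples of small dimension are given in Section 4.

\section{Cores and transversal slices}

We begin with three lemmas on root systems. We then recall the geometric facts on which the paper relies, and we study the tangent space of a slice at its base point.

\subsection{Dominant coweights and cores}

Let $T\subset G$ be a maximal torus, $\Phi$ the root system, $Q$ the root lattice and $W$ the Weyl group, with longest element $w_0$. As $G$ is adjoint, $Q$ is the character lattice of $T$. We view $I$ and its subsets as Dynkin diagrams, multiple edges and arrows included. For $K\subset I$, the notations $Q_K$ and $W_K$ refer to the subsystem with basis $K$.

The \emph{labels} of a coweight $\lambda$ are the integers $\lambda_i=\langle\lambda,\alpha_i\rangle$. We write $\lambda|_K$ for the coweight of type $K$ with labels $\lambda_i$, $i\in K$, and we set $\lambda^*=-w_0\lambda$. The elements of the coroot lattice are written $y=\sum_i y[i]\,\alpha_i^\vee$, and $\supp y=\{i \mid y[i]\neq0\}$. Thus $\mu\leq\lambda$ means that $\lambda-\mu$ lies in the coroot lattice and has nonnegative coefficients. By a \emph{pair} we always mean two dominant coweights $(\lambda,\mu)$ with $\mu\leq\lambda$.

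\begin{Def}
The \emph{core} of a pair $(\lambda,\mu)$ is the triple $(K,\lambda|_K,\mu|_K)$, where $K=\supp(\lambda-\mu)$. An isomorphism of cores is an isomorphism of Dynkin diagrams which preserves both families of labels. The pair is \emph{full} if $K=I$.
\end{Def}

\begin{exa}
In type $D_4$, with central node $2$, let $\mu$ and $\lambda$ have labels $(1,0,0,0)$ and $(0,0,1,1)$. Then $\lambda-\mu=\alpha_2^\vee+\alpha_3^\vee+\alpha_4^\vee$. The core has type $A_3$, with labels $(1,0,1)$ for $\lambda$ and $(0,0,0)$ for $\mu$.
\end{exa}

In the next three lemmas, $I$ is connected. For $\mu$ dominant, let $U_\mu$ be the set of the $y\geq0$ such that $\mu+y$ is dominant. Its minimal nonzero elements will be called the \emph{atoms} of $\mu$.

\begin{Lem}\label{atom}
Let $\gamma$ be an atom of $\mu$.
\begin{enumerate}
\item $\gamma$ is a positive coroot.
\item If $(\lambda,\mu)$ is a full pair, then $\gamma\leq\lambda-\mu$.
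\item If $\gamma$ is not a simple coroot, then $(\mu+\gamma)_p\leq1$ for all $p\in\supp\gamma$.
\end{enumerate}
\end{Lem}

\begin{proof}
The first point is a theorem of Stembridge \cite[\S2]{St}. The off-diagonal Cartan integers are nonpositive, so $U_\mu$ is stable under the coefficientwise minimum. The minimum of $\gamma$ and $\lambda-\mu$ is nonzero, hence equal to $\gamma$. This proves (2). If $p\in\supp\gamma$ and $(\mu+\gamma)_p\geq2$, then $\gamma-\alpha_p^\vee\in U_\mu$, and so $\gamma=\alpha_p^\vee$.
\end{proof}

\begin{Lem}\label{short}
If $(\lambda,\mu)$ is full, there is a short coroot $\gamma\in U_\mu$ with $\supp\gamma=I$ and $\gamma\leq\lambda-\mu$. (In simply laced type, all coroots count as short.)
\end{Lem}

\begin{proof}
The sum $\gamma_0$ of the simple coroots is a short coroot. Take $\gamma$ maximal among the short coroots with $\gamma_0\leq\gamma\leq\lambda-\mu$, and suppose that $(\mu+\gamma)_i<0$. Since $\gamma$ is short and positive, $\langle\gamma,\alpha_i\rangle=-1$. So $\gamma+\alpha_i^\vee$ is a short coroot, and maximality gives $(\lambda-\mu-\gamma)[i]=0$. But then $\lambda_i\leq(\mu+\gamma)_i<0$, a contradiction.
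\end{proof}

\begin{Lem}\label{selfdual}
Let $x$ be a dominant element of the coroot lattice. If $x[z]=x^*[z]=1$ for some $z\in I$, then $x=x^*$.
\end{Lem}

\begin{proof}
Only the types $A_m$, $D_m$ with $m$ odd, and $E_6$ have $-w_0\neq1$. We use Bourbaki's numbering. As $x$ is dominant and nonzero, it is greater than or equal to the highest coroot.

In type $A_m$, the sequence $x[1],\ldots,x[m]$ is positive and concave. If an interior term is $1$, then all terms are $1$. So $x[1]=x[m]=1$ in every case. Write $x=(a_1\geq\cdots\geq a_{m+1})$ with $\sum a_k=0$. Then $a_1=1$ and $a_{m+1}=-1$. Hence all $a_k$ lie in $\{1,0,-1\}$, and $x=x^*$.

In type $D_m$, write $x=(a_1,\ldots,a_m)$ with $a_1\geq\cdots\geq a_{m-1}\geq|a_m|$ and $\sum a_k$ even. We must show that $a_m=x[m]-x[m-1]$ is zero. This is the hypothesis if $z\geq m-1$. Otherwise $a_1\leq a_1+\cdots+a_z=1$. If $a_m\neq0$, all the $a_k$ are then $\pm1$, and their sum is odd, which is impossible.

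In type $E_6$, comparison with the highest coroot gives $z\in\{1,6\}$ and $x[3],x[5]\geq2$. So $x[1]=x[6]=1$. Dominance at the nodes $1$ and $6$ now gives $x[3]=x[5]=2$.
\end{proof}

\subsection{Slices}\label{slices}

Let $G_1$ be the kernel of the evaluation $G[t^{-1}]\to G$ at $t=\infty$. The \emph{slice} of a pair is the reduced variety
$$X^\lambda_\mu=\Grb^\lambda\cap G_1t^\mu,$$
with base point $t^\mu$. We write $\widehat X^\lambda_\mu$ for its completion at this point. We shall use the following known results.

\begin{itemize}
\item[(S1)] The slice is an irreducible normal affine variety of dimension $2\sum_i(\lambda-\mu)[i]$. The subset $Y_\mu=G_1t^\mu\cap t^\mu G_1$ of $G[t,t^{-1}]$ maps isomorphically onto the $G_1$-orbit of $t^\mu$ in $\Gr$. There are a $T$-module $A_\mu$, independent of $\lambda$, and a $T$-equivariant open embedding $A_\mu\times X^\lambda_\mu\to\Grb^\lambda$ extending the inclusion of the slice. The preimage of $\Grb^\nu$ is $A_\mu\times X^\nu_\mu$ for $\mu\leq\nu\leq\lambda$. See \cite{Ku}, \cite[\S2]{MOV} and \cite[\S2]{KWWY}.
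\item[(S2)] The smooth locus of $\Grb^\lambda$ is $\Gr^\lambda$ \cite{EM,MOV}.
\item[(S3)] The smooth locus of $X^\lambda_\mu$ carries a $T$-invariant symplectic form $\omega$. Its Poisson bracket has degree $-1$ for the grading by loop rotation \cite[\S2]{KWWY}.
\item[(S4)] Let $K=\supp(\lambda-\mu)$. Then $X^\lambda_\mu$ is $T$-equivariantly isomorphic to the slice of $(\lambda|_K,\mu|_K)$ for the adjoint group of type $K$. Here $T$ acts through the torus with character lattice $Q_K$. This is the Levi lemma \cite[\S3]{MOV}.
\end{itemize}
The slice in (S4) is the product of the slices attached to the connected components of $K$.

By (S1), we may view $X^\lambda_\mu$ as the set of the $x\in Y_\mu$ which lie in the closure of $G[[t]]t^\lambda G[[t]]$. Three symmetries are visible in this model.
\begin{itemize}
\item The group $\C^*$ acts by $z\cdot x(t)=z^\mu x(z^{-2}t)z^\mu$. From now on, degrees refer to this action. By (S3), the form $\omega$ has degree $2$.
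\item The centralizer of $\mu$ in $G$ acts by conjugation and commutes with $\C^*$. It contains $T$, as well as representatives of the stabilizer $W_\mu$ of $\mu$ in $W$.
\item The Chevalley anti-involution of $G$, which fixes $T$ pointwise, induces an involution $\iota$ of $X^\lambda_\mu$. It commutes with $\C^*$ and inverts the action of $T$.
\end{itemize}

Start from a variety, or from one of its completions, and take the reduced singular locus repeatedly. We call the last nonempty term the \emph{deepest stratum}. For $\Grb^\lambda$, each term is a union of Schubert varieties. By (S2), such a union can be smooth at $t^\mu$ only if it agrees with $\Gr^\mu$ near this point. So the deepest stratum of $X^\lambda_\mu$, and that of $\widehat X^\lambda_\mu$, is the base point.

\begin{Lem}\label{cancel}
Let $X,X'$ be slices and let $A,A'$ be vector spaces. Suppose that a torus $S$ acts on $X$ and $X'$, and acts linearly on $A$ and $A'$. If the completions of $A\times X$ and $A'\times X'$ at the base points are $S$-equivariantly isomorphic, then so are $\widehat X$ and $\widehat X'$.
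\end{Lem}

\begin{proof}
The isomorphism matches the deepest strata $\widehat A$ and $\widehat A'$. In particular $\dim X=\dim X'$. Compose it with the inclusion of $\widehat X$ and with the projection to $\widehat X'$. The resulting map is equivariant, and it is bijective on Zariski tangent spaces. So it is a closed embedding. Since $\widehat X'$ is integral and has the same dimension as $\widehat X$, it is an isomorphism.
\end{proof}

\subsection{Tangent weights}

Let $V$ be the Zariski tangent space of $X^\lambda_\mu$ at $t^\mu$. It is the quotient of the tangent space of $\Grb^\lambda$ by that of $\Gr^\mu$. Hence it is a subspace of
\begin{equation}\label{ambient}
\frac{\g((t))}{\g[[t]]+\Ad(t^\mu)\g[[t]]}\;=\;\bigoplus_{r\geq1}\Big(\ft\, t^{-r}\oplus\bigoplus_{\alpha\in\Phi}\g_{\alpha,r}\Big),\qquad \g_{\alpha,r}=\g_\alpha\, t^{\min(0,\langle\mu,\alpha\rangle)-r}.
\end{equation}
It is stable under $T\times\C^*$ and under the Lie algebra $\g[[t]]\cap\Ad(t^\mu)\g[[t]]$ of the stabilizer of $t^\mu$. The line $\g_{\alpha,r}$ has weight $\alpha$ and degree $|\langle\mu,\alpha\rangle|+2r$. The space $\ft\,t^{-r}$ has weight $0$ and degree $2r$.

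All these degrees are at least $2$. So $\C[X^\lambda_\mu]$ is positively graded, and the slice has an equivariant closed embedding in $V$. Moreover no product of generators has degree $2$, which gives
\begin{equation}\label{deg2}
\dim\C[X^\lambda_\mu]_2^T\leq|I|.
\end{equation}

We write $e_\alpha:\mathbb{G}_a\to G$ for the root subgroups.

\begin{Lem}\label{curve}
Let $\theta$ be a positive root, with coroot $\gamma$. Assume that $\nu=\mu+\gamma$ is dominant and that $\nu\leq\lambda$. Then the curve
$$C=\{t^\mu e_{-\theta}(zt^{-1})\mid z\in\C\}$$
lies in $X^\lambda_\mu$, and its tangent line is $\g_{-\theta,1}$. It is the fixed locus in $X^\lambda_\mu$ of the largest subtorus of $T\times\C^*$ acting trivially on this line. For $z\neq0$ we have, in $\Gr$,
\begin{equation}\label{sl2}
t^\mu e_{-\theta}(zt^{-1})=e_\theta\big(z^{-1}t^{1+\langle\mu,\theta\rangle}\big)\,t^\nu.
\end{equation}
\end{Lem}

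\begin{proof}
Formula \eqref{sl2} follows from the identity
$$\begin{pmatrix}1&0\\ z/t&1\end{pmatrix}=\begin{pmatrix}1&t/z\\0&1\end{pmatrix}\begin{pmatrix}t&0\\0&1/t\end{pmatrix}\begin{pmatrix}0&-1/z\\ z&t\end{pmatrix}.$$
It shows that $C\subset\Grb^\nu$, and clearly $C\subset G_1t^\mu$. In \eqref{ambient}, the line $\g_{-\theta,1}$ is the only summand on which the subtorus acts trivially. So the fixed locus embeds in this line. It contains $C$, which maps onto the line.
\end{proof}

Let $R\subset\Phi$ be the set of nonzero weights of $T$ in $V$, and let $R^+$ be the set of positive roots in $R$. For $\alpha\in R$, let $d(\alpha)$ be the smallest degree in which $\alpha$ occurs.

\begin{Prop}\label{weights}
Assume that $I$ is connected and that $(\lambda,\mu)$ is full.
\begin{enumerate}
\item The set $R$ is stable under $-1$ and $W_\mu$, and $d(\alpha)=|\langle\mu,\alpha\rangle|+2$ for all $\alpha\in R$.
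\item It contains $\sum_{j\in J}\alpha_j$ for each nonempty connected $J\subset I$. It also contains all the roots orthogonal to $\mu$.
\item For $i\neq j$, the largest $k$ such that $\alpha_j+k\alpha_i\in R$ is $-\langle\alpha_i^\vee,\alpha_j\rangle$.
\end{enumerate}
\end{Prop}

\begin{proof}
The symmetries in (1) come from \S\ref{slices}. The Lie algebra of the stabilizer contains $\ft\,t$, which sends $\g_{\alpha,r}$ onto $\g_{\alpha,r-1}$ for $r\geq2$. So $\g_{\alpha,1}\subset V$ for all $\alpha\in R$, and this gives $d(\alpha)$.

This Lie algebra also contains $\g_{-\alpha_i}$. If $\alpha$ and $\alpha-\alpha_i$ are positive roots, it sends $\g_{\alpha,1}=\g_\alpha t^{-1}$ onto $\g_{\alpha-\alpha_i,1}$. Hence $R^+$ is a lower set in the poset of positive roots.

Take $\gamma$ as in Lemma \ref{short}, and let $\theta$ be the corresponding long root. By Lemma \ref{curve} and (1), we have $\theta\in R^+$. The coefficient of $\alpha_i$ in $\theta$ is $r_i\gamma[i]\geq r_i$, where $r_i=|\theta|^2/|\alpha_i|^2$. So $R^+$ contains every positive root below $\sum_i r_i\alpha_i$. This includes the sums in (2). It also gives (3), because $-\langle\alpha_i^\vee,\alpha_j\rangle\leq r_i$. Finally, every root orthogonal to $\mu$ is $W_\mu$-conjugate to a simple root.
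\end{proof}

In particular, $T$ acts faithfully on the slice of a full pair, whether or not $I$ is connected.

\section{Cores and isomorphisms of slices}

We now compare two slices $X=X^\lambda_\mu$ and $X'=X^{\lambda'}_{\mu'}$, attached to groups $G$ and $G'$. Both pairs are assumed to be full. Objects relative to $G'$ carry a prime.

\subsection{From formal isomorphisms to graded isomorphisms}

\begin{Def}
A \emph{graded isomorphism} $f:X\to X'$ is an isomorphism of varieties which commutes with $\C^*$ and is equivariant for some isomorphism $T\to T'$. Its \emph{lattice map} is the isomorphism $\varphi:Q\to Q'$ such that $f$ sends tangent vectors of weight $\alpha$ to tangent vectors of weight $\varphi(\alpha)$.
\end{Def}

The next statement involves an auxiliary torus, which will be needed for the induction.

\begin{Prop}\label{graded}
Let $S$ be a torus with homomorphisms to $T$ and to $T'$. Assume that $\widehat X$ and $\widehat X'$ are $S$-equivariantly isomorphic. Then there is a graded isomorphism $X\to X'$ whose lattice map satisfies $\varphi(\alpha)|_S=\alpha|_S$ for all $\alpha\in Q$.
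\end{Prop}

\begin{proof}
Identify the two completed local rings with a ring $B$, with maximal ideal $\m$ and of dimension $2n>0$. Let $\Theta$ be its module of continuous derivations, and let $\Omega^k$ be the module of alternating $k$-linear forms on $\Theta$. As $X$ is normal, $\Theta$ and $\Omega^k$ are the completions of the modules of vector fields and of $k$-forms on the smooth locus of $X$. The same holds for $X'$. We thus have two closed forms $\omega,\omega'\in\Omega^2$ and two Euler derivations $E,E'\in\Theta$, all invariant under $S$. Each form identifies $\Theta$ with $\Omega^1$, and its $n$-th power is a basis of $\Omega^{2n}$.

Every element of $\Theta$ preserves $\m$. Otherwise $B$ would be a power series ring in one variable over a subring, by Zariski's lemma, and its deepest stratum would not be a point.

\emph{Step 1: we may assume that $\omega=\omega'$.} We apply Moser's method. Since $L_E\omega=2\omega$ and $L_{E'}\omega'=2\omega'$, we have
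$$\omega'-\omega=d\kappa,\qquad \kappa=\tfrac12(i_{E'}\omega'-i_E\omega).$$
Put $\omega_s=(1-s)\omega+s\omega'$, and write $\omega_s^n=h_s\omega^n$ with $h_s\in B[s]$. The reduction of $h_s$ modulo $\m$ is a polynomial in $s$ which vanishes neither at $0$ nor at $1$. Choose a smooth path from $0$ to $1$ in $\C$ which avoids its zeros. Along this path, $h_s$ is a unit of $B$.

The endomorphism $N_s=\omega^{-1}\omega_s$ of the torsion-free module $\Theta$ has characteristic polynomial $P_s(y)^2$, where $P_s(y)\omega^n=(y\omega-\omega_s)^n$. By the Cayley--Hamilton theorem, $N_s$ is invertible along the path, and $h_s^2N_s^{-1}$ is polynomial in $s$. So there is a unique $v_s\in\Theta$ with $i_{v_s}\omega_s=-\kappa$. It is $S$-invariant, and its action on each $B/\m^k$ is rational in $s$, without poles on the path.

Integrate $v_s$ along the path. In each finite-dimensional algebra $B/\m^k$ this is a linear differential equation, and the solutions are compatible. We obtain automorphisms $g_s$ of $\widehat X$ which commute with $S$, with $g_0=1$ and
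$$\frac{d}{ds}\,g_s^*\omega_s=g_s^*(d\,i_{v_s}\omega_s+d\kappa)=0.$$
Thus $g_1^*\omega'=\omega$, and we modify the identification by $g_1$.

\emph{Step 2: we may assume moreover that $T\times\C^*$ and $T'\times\C^*$ commute.} Let $H$ be the group of pairs $(g,c)$, where $g$ is an automorphism of $B$ which commutes with $S$ and multiplies the Poisson bracket by $c\in\C^*$. Both tori map to $H$.

The ideal $\m$ is Poisson, so the same definition applied to $B/\m^{k+1}$ gives a linear algebraic group $\widetilde H_k$ for each $k\geq1$. The images of the $\widetilde H_j$ in $\widetilde H_k$, for $j\geq k$, form a decreasing sequence of closed subgroups. It stabilizes at some subgroup $H_k$. Then $H=\varprojlim H_k$, and $H_{k+1}\to H_k$ is surjective with unipotent kernel $N_k$.

Choose a maximal torus $M_1\subset H_1$ containing the image of $T\times\C^*$. Choose $a_1\in H_1$ which conjugates the image of $T'\times\C^*$ into $M_1$. Suppose that $M_k$ and $a_k$ have been constructed with the same properties. The preimage of $M_k$ in $H_{k+1}$ is connected and solvable. So it equals $M_{k+1}\ltimes N_k$ for some torus $M_{k+1}$ containing the image of $T\times\C^*$. Every torus in this group is $N_k$-conjugate to a subtorus of $M_{k+1}$. Hence $a_k$ has a lift $a_{k+1}$ which conjugates the image of $T'\times\C^*$ into $M_{k+1}$.

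After conjugation by the limit of the $a_k$, the two tori commute. Now $\omega'$ is a scalar multiple of $\omega$, and we rescale it so that $\omega'=\omega$.

\emph{Step 3: the two actions coincide.} Let $\mathfrak d$ be the space of the $D\in\Theta$ which commute with $T\times\C^*$ and satisfy $L_D\omega=0$. For $D\in\mathfrak d$, the function $h=i_Ei_D\omega$ is $T$-invariant of degree $2$, and $dh=2\,i_D\omega$. So $h$ determines $D$, and \eqref{deg2} gives $\dim\mathfrak d\leq|I|$. Since $T$ acts faithfully, $\mathfrak d=\ft$.

It follows that $\ft'\subset\ft$ and $E'-E\in\ft$. By symmetry $\ft=\ft'$, so $T=T'$ as groups of automorphisms of $B$. This identification is compatible with the maps from $S$, since all our modifications commute with $S$.

Put $\xi=E'-E$. The involutions $\iota$ of $X$ and of $X'$ show that $E\xi$ and $E'\xi$ have trace zero on $\m/\m^2$. So $\xi^2$ has trace zero. As the eigenvalues of $\xi$ are integers, they vanish, and $\xi=0$. Finally, $\C[X]$ and $\C[X']$ both equal the sum of the eigenspaces of $E$ in $B$.
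\end{proof}

\begin{Cor}\label{split}
Let $X\to X'$ be a graded isomorphism with lattice map $\varphi$. There is a bijection $L\mapsto L'$ between the connected components of $I$ and of $I'$ such that $\varphi(Q_L)=Q'_{L'}$. The restriction of $\varphi$ to $Q_L$ is the lattice map of a graded isomorphism between the corresponding factors of $X$ and $X'$.
\end{Cor}

\begin{proof}
We have $\varphi(R)=R'$. By Proposition \ref{weights}, the set $R\cap Q_L$ contains the simple roots of $L$ and the sums of two adjacent ones. So the sets $R\cap Q_L$ form the finest partition of $R$ into subsets with independent spans, and $\varphi$ respects this partition. The factor attached to $L$ is the fixed locus of the subtorus annihilated by $Q_L$. Indeed, the $T$-fixed points of $\Gr$ are the $t^\nu$, so the base point is the only $T$-fixed point of a slice.
\end{proof}

\subsection{Determination of the diagram and of $\mu$}

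Until the end of this section, $I$ and $I'$ are connected. An isomorphism of Dynkin diagrams and the maps which it induces on roots and on coweights are denoted by the same letter.

\begin{Prop}\label{diagram}
The lattice map of a graded isomorphism $X\to X'$ can be written
\begin{equation}\label{factor}
\varphi=\varepsilon\, w\,\sigma,
\end{equation}
where $\varepsilon=\pm1$, $w\in W'_{\mu'}$, and $\sigma:I\to I'$ is an isomorphism of Dynkin diagrams such that $\sigma(\mu)=\mu'$.
\end{Prop}

\begin{proof}
The map $\varphi$ sends $R$ onto $R'$ and preserves the function $d$. Put $\ell(\alpha)=\langle\mu',\varphi(\alpha)\rangle$. By Proposition \ref{weights}, we have $|\ell(\alpha)|=|\langle\mu,\alpha\rangle|$ on $R$. In particular $\ell(\alpha_i)=\pm\mu_i$.

Let $i\neq j$ be two nodes with $\mu_i,\mu_j>0$, such that $\mu$ vanishes at the nodes between them. The sum of the simple roots along the path from $i$ to $j$ lies in $R$. So $|\ell(\alpha_i)+\ell(\alpha_j)|=\mu_i+\mu_j$, and the signs at $i$ and $j$ agree. As $I$ is connected, there is a sign $\varepsilon$ such that $\ell=\varepsilon\langle\mu,\cdot\,\rangle$.

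By Proposition \ref{weights}(2), $\varepsilon\varphi$ sends the roots orthogonal to $\mu$ onto the roots orthogonal to $\mu'$. The image of the positive ones is cut out by a linear form, so it is a positive system. It is therefore obtained from the standard one by some $w\in W'_{\mu'}$. Put $\sigma=\varepsilon w^{-1}\varphi$. Then $\langle\mu',\sigma(\alpha)\rangle=\langle\mu,\alpha\rangle$ for all $\alpha$, and $\sigma(R^+)=R'^+$.

The simple roots are the elements of $R^+$ which are not sums of two or more elements of $R^+$. So $\sigma$ induces a bijection $I\to I'$. It preserves the Cartan integers by Proposition \ref{weights}(3).
\end{proof}

\subsection{Determination of $\lambda$}

\begin{Th}\label{top}
The factorization \eqref{factor} can be chosen so that $\sigma(\lambda)=\lambda'$.
\end{Th}

\begin{proof}
We argue by induction on $\dim X$. Each factor in \eqref{factor} is the lattice map of a graded isomorphism: use $\iota$, a representative of $w$, and an isomorphism $G\to G'$ inducing $\sigma$. We may therefore assume that $G=G'$, $\mu=\mu'$, and that our isomorphism $f:X^\lambda_\mu\to X^{\lambda'}_\mu$ commutes with $T\times\C^*$. It is enough to prove that
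\begin{equation}\label{goal}
\lambda'=\lambda,\qquad\text{or}\qquad\mu=0\ \text{ and }\ \lambda'=\lambda^*.
\end{equation}
Indeed, in the second case the factorization $1=(-1)\,w_0\,(-w_0)$ has the required form. If $|I|=1$, then $\lambda=\lambda'$ by the dimension formula. So let $|I|\geq2$, and put $u=\lambda-\mu$ and $u'=\lambda'-\mu$.

We choose an atom $\gamma$ of $\mu$ as follows. If some atom is not simple, we take such an atom. Otherwise we take an atom $\alpha_p^\vee$ for which $\max(u[p],u'[p])$ is largest. By Lemma \ref{atom}, $\gamma$ is the coroot of a positive root $\theta$, and $\gamma\leq u$, $\gamma\leq u'$. Set
$$\nu=\mu+\gamma,\quad x=u-\gamma,\quad x'=u'-\gamma,\quad J=\supp\gamma,\quad K=\supp x,\quad K'=\supp x'.$$
Both $K$ and $K'$ contain $I\setminus J$. Note also that $\langle\nu,\theta\rangle=\langle\mu,\theta\rangle+2\geq2$.

Let $S$ be the identity component of $\ker\theta\subset T$. The curve $C$ of Lemma \ref{curve} is the fixed locus of the same torus in both slices, so $f(C)=C$. The complement of the base point in $C$ is a single $T$-orbit. After composing $f$ with an element of $T$, we may thus assume that it fixes a point $y\neq t^\mu$ of $C$.

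By (S1), $f$ gives an $S$-equivariant isomorphism between the completions of $\Grb^\lambda$ and $\Grb^{\lambda'}$ at $y$. By \eqref{sl2}, we have $y=g\,t^\nu$ for an element $g\in G[[t]]$ which commutes with $S$. Translating by $g^{-1}$, we get such an isomorphism at $t^\nu$. Now (S1) and Lemma \ref{cancel} give an $S$-equivariant isomorphism
$$\widehat X^\lambda_\nu\simeq\widehat X^{\lambda'}_\nu.$$

If these slices are points, then $\lambda=\nu=\lambda'$. Otherwise we apply (S4), Proposition \ref{graded}, Corollary \ref{split} and the induction hypothesis. We obtain a bijection $L\mapsto L'$ between the components of $K$ and those of $K'$. For each $L$ we also obtain an isomorphism
$$\psi=\varepsilon w\sigma:Q_L\to Q_{L'},\qquad\text{with}\quad\psi(\alpha)|_S=\alpha|_S.$$
From here on $\varepsilon$, $w$ and $\sigma$ denote these new data, which depend on $L$. The element $w\in W_{L'}$ fixes $\nu|_{L'}$, and the diagram isomorphism $\sigma:L\to L'$ preserves the labels of $\nu$ and sends $\lambda|_L$ to $\lambda'|_{L'}$. Write $x_L=\sum_{i\in L}x[i]\alpha_i^\vee$, and define $x'_{L'}$ similarly. Distinct components are not adjacent, so
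$$\sigma(x_L)=x'_{L'}.$$
In particular $|K|=|K'|$.

The root $\theta$ is primitive in $Q$. Hence the condition on $S$ says that $\psi(\alpha)=\alpha+c(\alpha)\theta$ with $c(\alpha)\in\Z$. On the other hand $\langle\nu,\psi(\alpha)\rangle=\varepsilon\langle\nu,\alpha\rangle$. Together these give
\begin{equation}\label{key}
\psi(\alpha)=\alpha+c(\alpha)\theta,\qquad c(\alpha)=(\varepsilon-1)\frac{\langle\nu,\alpha\rangle}{\langle\nu,\theta\rangle}\in\Z\qquad(\alpha\in Q_L).
\end{equation}

There are four cases for a component $L$. In the first two we show that $L'=L$ and $x'_L=x_L$. In the last two we prove \eqref{goal} directly. This suffices: if every component falls under the first two cases, then $x=x'$ and $\lambda=\lambda'$.

\medskip
\emph{Case 1: $\varepsilon=1$.} By \eqref{key}, $\psi$ is the identity, and $L'=L$. Then $\sigma=w^{-1}$ is an element of $W_L$ which preserves the simple roots. So $\sigma=1$ and $x'_L=x_L$.

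\medskip
\emph{Case 2: $\varepsilon=-1$ and $\nu|_L=0$.} Again $\psi$ is the identity and $L'=L$. This time $\sigma=-w^{-1}$ is the opposition involution of $L$. So $x'_L=x_L^*$, where the star is relative to $L$. The labels of $x_L$ on $L$ are those of $\lambda$, so $x_L$ is dominant for $L$. We may assume that the involution is not trivial. Then $L$ is simply laced and $|L|\geq2$. By Lemma \ref{selfdual}, it is enough to find $z\in L$ with $x[z]=x'[z]=1$.

Since $\nu\neq0$, we have $L\neq I$. Choose adjacent nodes $p\notin L$ and $q\in L$. As $L$ is a component of both $K$ and $K'$, we have $x[p]=x'[p]=0$, and so $p\in J$.

Assume first that $\gamma$ is not simple. Then $\nu_p\leq1$ by Lemma \ref{atom}, and
$$0\leq\lambda_p\leq\nu_p+x[q]\langle\alpha_q^\vee,\alpha_p\rangle\leq1-x[q].$$
So $x[q]=1$. Likewise $x'[q]=1$, and we take $z=q$.

Assume now that $\gamma$ is simple. Then $\gamma=\alpha_p^\vee$ and $u[p]=u'[p]=1$. By the choice of $\gamma$, every atom is a simple coroot $\alpha_z^\vee$ with $u[z]=u'[z]=1$. So it is enough to find an atom supported in $L$. Here $L$ is a component of the tree $I$ with $p$ removed, and $q$ is its only node adjacent to $p$. From $\nu_q=0$ we get $\mu_q\geq1$. Let $Z$ be a component of $L\setminus\{q\}$, and let $\beta$ be its highest coroot. The only node outside $Z$ which is adjacent to $Z$ is $q$, and $\langle\beta,\alpha_q\rangle=-1$ because $L$ is simply laced. Hence $\beta\in U_\mu$, and any atom below $\beta$ is supported in $L$.

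\medskip
\emph{Case 3: $\varepsilon=-1$, $\nu|_L\neq0$ and $K=I$.} Now $L=L'=I$, and $\psi$ is an automorphism of $\Phi$. By \eqref{key}, the image of $\psi-1$ spans the line through $\theta$. So $\psi$ is the reflection $s_\theta$. The diagram automorphism $\sigma$ then lies in $-W$. Thus $\sigma=-w_0$ and $\lambda'=\lambda^*$.

Moreover $s_\theta\nu=-\nu$, that is, $\nu=\frac12\langle\nu,\theta\rangle\gamma$. So $\gamma$ is dominant. Therefore $J=I$, the atom $\gamma$ is not simple, and all the labels of $\nu$ are at most $1$ by Lemma \ref{atom}. This forces $\langle\nu,\theta\rangle=2$. Hence $\nu=\gamma$ and $\mu=0$, which proves \eqref{goal}.

\medskip
\emph{Case 4: $\varepsilon=-1$, $\nu|_L\neq0$ and $K\neq I$.} Then $K'\neq I$ as well. Let $a\in L$ be a node with $\nu_a>0$. By \eqref{key},
$$-\psi(\alpha_a)=k\theta-\alpha_a,\qquad k=2\nu_a/\langle\nu,\theta\rangle\in\Z_{>0}.$$
This is a root of $L'$, and it is positive since it pairs positively with $\nu$. So $a\in J$ and $J\setminus\{a\}\subset L'$. As $K'$ contains $I\setminus J$, we get $K'=I\setminus\{a\}$. In particular, $a$ is the only node of $L$ at which $\nu$ does not vanish.

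Put $b=\sigma(a)$. The same argument for $\psi^{-1}$ gives $b\in J$ and $K=I\setminus\{b\}$. Thus $a\neq b$, and $\gamma$ is not simple. Lemma \ref{atom} gives $\nu_a=\nu_b=1$. Since $k$ is an integer, $\langle\nu,\theta\rangle=2$. So $\langle\mu,\theta\rangle=0$, which means that $\mu|_J=0$.

Let $M=L\setminus\{a\}$. By \eqref{key}, $\psi$ is the identity on $Q_M$, and so $M=L'\setminus\{b\}$. A neighbour of a node of $L$ lies in $L\cup\{b\}$, and a neighbour of $b$ lies in $L'\cup\{a\}$. As $I$ is connected, it follows that $I=M\cup\{a,b\}$. Thus $K=L$ and $K'=L'$ are connected, and $a,b$ are end nodes of $I$.

On $J$, the coroot $\gamma$ has the same labels as $\nu$, namely $1$ at $a$ and $b$ and $0$ elsewhere. A dominant coroot has two nonzero labels only in type $A$. So $J$ is a diagram of type $A$ with ends $a$ and $b$.

If $J=I$, then $\mu=0$. The isomorphism $\sigma:I\setminus\{b\}\to I\setminus\{a\}$ sends $a$ to $b$, so it is the restriction of $-w_0$. Hence $\lambda'=\gamma+\sigma(x)=\lambda^*$, and \eqref{goal} holds.

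It remains to exclude $J\neq I$. In that case $I$ has a branch node, so it is of type $D$ or $E$. We have $w\in W_M$, and $w\sigma=-1$ on $Q_M$. So $\sigma$ acts on $M$ as the opposition involution of $M$. Being an involution on $M$, it extends to an automorphism $\tau$ of $I$ which exchanges $a$ and $b$. There are only two possibilities.
\begin{itemize}
\item $I$ has type $D_n$ with $n\geq4$, and $M$ has type $A_{n-2}$. Then $\tau$ is trivial on $M$, but the opposition involution of $M$ is not.
\item $I$ has type $E_6$, and $M$ has type $D_4$. Then the opposition involution of $M$ is trivial, but $\tau$ is not trivial on $M$.
\end{itemize}
Both are contradictions, and the proof is complete.
\end{proof}

\section{Applications and examples}

We return to arbitrary pairs and derive the classification. We then determine in which affine Grassmannians a given singularity occurs, and we list the slices of dimension at most four.

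\subsection{Classification of the singularities}

\begin{Th}\label{main}
Let $(\lambda,\mu)$ and $(\lambda',\mu')$ be pairs for two complex semisimple adjoint groups $G$ and $G'$. The following assertions are equivalent.
\begin{enumerate}
\item $(\Grb^\lambda,t^\mu)$ and $(\Grb^{\lambda'},t^{\mu'})$ are smoothly equivalent.
\item The completions $\widehat X^\lambda_\mu$ and $\widehat X^{\lambda'}_{\mu'}$ are isomorphic.
\item The two pairs have isomorphic cores.
\item The varieties $X^\lambda_\mu$ and $X^{\lambda'}_{\mu'}$ are isomorphic.
\end{enumerate}
\end{Th}

\begin{proof}
Smoothly equivalent singularities have isomorphic completions after multiplication by suitable affine spaces. So (1) implies (2), by (S1) and Lemma \ref{cancel}.

Assume (2). If the slices are points, both cores are empty. Otherwise, by (S4), we may suppose that both pairs are full. Proposition \ref{graded}, with $S$ trivial, provides a graded isomorphism. Corollary \ref{split} matches the connected components of the two cores, and Theorem \ref{top} shows that matched components are isomorphic. This proves (3).

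By (S4), (3) implies (4). Finally, an isomorphism of slices preserves the deepest stratum, which is the base point. So (4) implies (1), by (S1).
\end{proof}

\begin{Rem}
The Schubert varieties of a complex reductive group are isomorphic to those of its adjoint quotient. The theorem therefore holds for all complex reductive groups.
\end{Rem}

\subsection{Comparison of different groups}

\begin{Cor}\label{occur}
Let $(\lambda,\mu)$ be a pair for $G$, and let $K=\supp(\lambda-\mu)$. The singularity $(\Grb^\lambda,t^\mu)$ occurs, up to smooth equivalence, in a spherical Schubert variety for $G'$ if and only if $K$ is isomorphic to an induced subdiagram of $I'$.
\end{Cor}

\begin{proof}
The condition is necessary by Theorem \ref{main}. Conversely, assume $K\subset I'$. Let $\mu'$ have the labels of $\mu$ on $K$ and large labels elsewhere, and put $\lambda'=\mu'+\sum_{i\in K}(\lambda-\mu)[i]\,\alpha_i'^\vee$. Then $(\lambda',\mu')$ is a pair with the same core as $(\lambda,\mu)$.
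\end{proof}

\begin{Cor}
The singularity $(\Grb^\lambda,t^\mu)$ is smoothly equivalent to a singularity of a nilpotent orbit closure in some $\mathfrak{gl}_N$ if and only if every component of its core has type $A$.
\end{Cor}

\begin{proof}
By \cite{Lu}, the closure of the nilpotent orbit attached to a partition of $N$ is open in the corresponding Schubert variety for $GL_N$, compatibly with the strata. Conversely, a pair for $GL_n$ becomes a pair of partitions of some $N\geq n$ after adding a multiple of $(1,\ldots,1)$, and it has the same core when viewed as a pair for $GL_N$. It remains to apply Corollary \ref{occur}.
\end{proof}

\begin{Cor}
Let $G$ be simple and let $\lambda\neq0$ be a dominant element of the coroot lattice. The singularity of $\Grb^\lambda$ at $t^0$ determines $G$, and it determines $\lambda$ up to a diagram automorphism.
\end{Cor}

\begin{proof}
The pair $(\lambda,0)$ is full, so its core is $(I,\lambda,0)$.
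\end{proof}

\subsection{Examples}

A slice has dimension $2$ when its core is a single node with labels $\lambda_1=m+2$ and $\mu_1=m$. It is then the Kleinian singularity $A_{m+1}$ \cite{MOV}.

In dimension $4$, the cores fall into three families.
\begin{itemize}
\item Two non-adjacent nodes, with $\lambda-\mu=\alpha_1^\vee+\alpha_2^\vee$. The slice is a product of two Kleinian singularities.
\item A single node, with $\lambda_1=\mu_1+4$.
\item Two nodes joined by an edge of multiplicity $r\in\{1,2,3\}$, with $\lambda-\mu=\alpha_1^\vee+\alpha_2^\vee$. Let $\alpha_2$ be long. Then $(\lambda_1,\lambda_2)=(\mu_1+1,\ \mu_2+2-r)$, where $\mu_1\geq0$ and $\mu_2\geq\max(0,r-2)$.
\end{itemize}
By Theorem \ref{main}, the only isomorphisms in this list come from exchanging the two nodes in the types $A_1\times A_1$ and $A_2$.

In the third family, the singularity is isolated exactly when $\mu_1=0$ and $\mu_2<r$. This leaves five cases. The table gives their names in \cite{MOV}, their cores, and the degrees of Proposition \ref{weights}.

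\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
singularity & diagram & $(\lambda_1,\lambda_2)$ & $(\mu_1,\mu_2)$ & $(d(\alpha_1),d(\alpha_2))$\\
\hline
$a_2$ & $A_2$ & $(1,1)$ & $(0,0)$ & $(2,2)$\\
\hline
$c_2$ & $B_2$ & $(1,0)$ & $(0,0)$ & $(2,2)$\\
\hline
$ac_2$ & $B_2$ & $(1,1)$ & $(0,1)$ & $(2,3)$\\
\hline
$cg_2$ & $G_2$ & $(1,0)$ & $(0,1)$ & $(2,3)$\\
\hline
$ag_2$ & $G_2$ & $(1,1)$ & $(0,2)$ & $(2,4)$\\
\hline
\end{tabular}
\end{center}

These five cores are pairwise non-isomorphic, in agreement with Juteau's theorem \cite{Ju}.

\end{document}
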